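\documentclass[10pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cut}{\operatorname{cut}}
\def\phi{{\varphi}}
\def\eps{{\varepsilon}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A Criterion for Monge Solutions and the Rigidity\\ of Polar Factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the smooth costs with non-degenerate mixed derivatives whose multi-marginal Monge-Kantorovich problem is solved by a map for all absolutely continuous marginals. The only obstruction is a pair of points that we call a fork, and existence for all such marginals implies uniqueness. Three classifications follow, in every dimension $d\geq 2$. For $N\geq 4$, a non-degenerate analytic vector field has a polar factorization through a measure preserving $N$-involution, for every density, if and only if it is $N$-monotone or belongs to one of two affine families. For $N\geq 3$ identical particles with a radial pair potential $V$, the Monge ansatz is valid for every density if and only if $V$ is minimal at the origin. Finally, the quadratic cost attached to a connected graph always has Monge solutions if and only if the graph is distance-hereditary.
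\end{abstract}

\section{Introduction}

Let $\Omega$ be a domain in $\R^d$. A vector field $u:\Omega\to\R^d$ is {\it $N$-monotone} if
\[
\sum_{i=1}^N\langle u(x_i),x_i-x_{i+1}\rangle\geq 0\quad\hbox{whenever $x_1,\dots,x_N\in\Omega$ and $x_{N+1}=x_1$.}
\]
Rockafellar \cite{Roc} identified the fields that have this property for all $N$ as subgradients of convex functions, and Krauss \cite{Kra} described the case $N=2$ by means of anti-symmetric saddle functions. Intermediate values of $N$ were treated by Galichon and Ghoussoub \cite{GG}. Brenier's polar factorization \cite{Br} extends the reach of the first result to every bounded field that is {\it non-degenerate}, meaning that preimages of null sets are null: such a field is the gradient of a convex function composed with a measure preserving map.

Ghoussoub and Moameni proposed the corresponding extension for $N=2$ in \cite{GM1}, and for all $N$ in \cite{GM2}. Let $\mu$ be a probability measure with compact support $K\subset\Omega$. An {\it $N$-involution} is a $\mu$-preserving map $S$ with $S^N=I$ a.e. We say that $u$ has a {\it polar factorization of order $N$} with respect to $\mu$ if there are an $N$-involution $S$ and a continuous function $H$ on $K^N$, whose $N$ cyclic shifts add up to zero, such that
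\begin{equation}\label{polar}
(u(x),0,\dots,0)\in\partial H(x,\cdot)(Sx,\dots,S^{N-1}x)\quad\hbox{for $\mu$-a.e. $x$.}
\end{equation}
Here $\partial$ is the subdifferential of convex analysis on $K^{N-1}$. The existence of such a factorization is a question about the Monge-Kantorovich problem
\begin{equation}\label{MK}
\sup\Big\{\int c(x_1,\dots,x_N)\,d\pi;\ \hbox{$\pi$ has marginals $\mu_1,\dots,\mu_N$}\Big\},
\end{equation}
with all $\mu_i$ equal to $\mu$ and
\begin{equation}\label{cu}
c(x_1,\dots,x_N)=\sum_{i=1}^N\langle u(x_i),x_{i+1}\rangle.
\end{equation}
One needs an optimal plan carried by the graph of $x\to(Sx,\dots,S^{N-1}x)$. The problem of deciding which costs have this property is raised in \cite{GM2}, with the Coulomb interaction as the leading example.

Behind it lies a basic problem of multi-marginal transport \cite{Pa3}. Call an optimal plan for (\ref{MK}) a {\it Monge solution} if it is carried by a graph over the first variable. For which costs do Monge solutions exist? Many sufficient conditions are known, and so are several counterexamples. Our main result is a condition that is both necessary and sufficient.

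Let $\Omega_1,\dots,\Omega_N$ be open subsets of $\R^d$ and let $c$ be smooth on their product. We write $\nabla_ic$ for the gradient in $x_i$, and $D_{ij}c$ for the derivative of $\nabla_ic$ with respect to $x_j$. Given points $X=(x_i)$, $Y=(y_i)$ and a set of indices $J$, let $X^J$ be obtained from $X$ by replacing $x_i$ with $y_i$ for $i\in J$.

\begin{definition}\label{fork}\rm Let $X\neq Y$ and $U=\{i;\,x_i\neq y_i\}$. The pair $(X,Y)$ is a {\it fork} if $x_1=y_1$ and
\begin{enumerate}
\item[(F1)] $\nabla_ic(X)=\nabla_ic(Y)$ for every $i\notin U$;
\item[(F2)] there are real numbers $(\lambda_i)_{i\in U}$ such that $c(X^J)\leq c(X)+\sum_{i\in J}\lambda_i$ for all $J\subset U$, with equality exactly when $J=\emptyset$ or $J=U$.
\end{enumerate}
\end{definition}

Throughout the paper, marginals are compactly supported probability measures. A measure is called {\it smooth} if it has a density in $C_c^\infty$.

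\begin{theorem}\label{main} Let $N\geq2$. Assume that at each point, every matrix $D_{ij}c$ with $i\neq j$ is either zero or invertible, and that the invertible ones form a connected graph on $\{1,\dots,N\}$. The following are then equivalent.
\begin{enumerate}
\item Problem $(\ref{MK})$ has a Monge solution for all smooth marginals.
\item For all absolutely continuous marginals, problem $(\ref{MK})$ has a unique optimal plan, and this plan is a Monge solution.
\item The cost $c$ has no fork.
\end{enumerate}
\end{theorem}

The third condition involves only two points and no measure. It can be localized so as to apply to problems with equal marginals, and this leads to complete answers for three classes of costs.

\begin{theorem}\label{fields} Let $d\geq2$ and $N\geq4$, and let $u$ be a non-degenerate real analytic vector field on a connected open set $\Omega\subset\R^d$. Then $u$ has a polar factorization of order $N$ with respect to every smooth $\mu$ if and only if one of the following holds:
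\begin{enumerate}
\item $u$ is $N$-monotone;
\item $N$ is even and $u(x)=Ax+b$ with $A^T=A$;
\item $N=4$ and $u(x)=Ax+b$ with $(A^{-1}A^T)^2=I$.
\end{enumerate}
In these cases, the factorization exists for every absolutely continuous $\mu$.
\end{theorem}

\begin{theorem}\label{pairs} Let $d\geq2$ and $N\geq3$. Let $V:[0,\infty)\to(-\infty,+\infty]$ be continuous, and finite and smooth on $(0,\infty)$. The problem
\[
\inf\Big\{\int\sum_{i<j}V(|x_i-x_j|)\,d\pi;\ \hbox{all $N$ marginals of $\pi$ equal $\mu$}\Big\}
\]
has a Monge solution for every smooth $\mu$ on $\R^d$ if and only if $V(r)\geq V(0)$ for all $r$.
\end{theorem}

A connected graph is {\it distance-hereditary} if each of its induced paths is a shortest path.

\begin{theorem}\label{graphs} Let $d\geq2$, let $G$ be a connected graph on $\{1,\dots,N\}$, and let
\[
c_G(x_1,\dots,x_N)=\sum_{\{i,j\}\ {\rm edge\ of}\ G}\langle x_i,x_j\rangle\quad\hbox{on $(\R^d)^N$.}
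\]
Then $c_G$ has the equivalent properties of Theorem \ref{main} if and only if $G$ is distance-hereditary.
\end{theorem}

Some examples and comparisons will put these statements in context.\\

\textbf{1. Twist conditions:} For $N=2$, condition (F2) is automatic, and the absence of forks is the usual twist condition that $x_2\to\nabla_1c(x_1,x_2)$ be injective. For general $N$, sufficient conditions were given by Gangbo and \'Swi\c{e}ch \cite{GS}, by Pass \cite{Pa1}, and by Kim and Pass \cite{KP}, whose twist on splitting sets rules out forks. Pass and Vargas-Jim\'enez \cite{PV1,PV2,PV3} weakened that condition by using the regularity of several marginals and by exchanging coordinates between points of contact. Our proof of (3)$\Rightarrow$(2) uses both of these ideas. What we add is that a minimal counterexample satisfies the {\it strict} inequalities in (F2), and that these inequalities are enough to build smooth marginals with no Monge solution.\\

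\textbf{2. Monotone fields and three marginals:} When $c$ is a sum of two-body terms, (F2) is equivalent to
\begin{equation}\label{cuts}
\cut(J):=c(X)+c(Y)-c(X^J)-c(X^{U\setminus J})>0\quad\hbox{for $\emptyset\neq J\subsetneq U$;}
\end{equation}
see Section \ref{twobody}. Consider for instance $c=\langle x_1,x_2+x_3\rangle+\langle u(x_2),x_3\rangle$ on $\R^d\times\Omega\times\R^d$, where $u$ is smooth and $Du$ is invertible. Then (F1) reads $y_3-x_3=x_2-y_2$, and (\ref{cuts}) reads $\langle u(y_2)-u(x_2),y_2-x_2\rangle<0$. This cost therefore has Monge solutions for all smooth marginals precisely when $u$ is monotone.\\

\textbf{3. Factorizations of order two and three:} The bound $N\geq4$ in Theorem \ref{fields} is sharp. Let $N\in\{2,3\}$, let $R\neq I$ be an orthogonal matrix with $R^N=I$, and let $u-R$ be smooth with a small Lipschitz constant $\eps$. Such a field is not monotone. For $N=2$, the cost (\ref{cu}) is twisted. For $N=3$, setting $\delta=Y-X$, condition (F1) gives $\delta_3=-R\delta_2+O(\eps|\delta_2|)$, so that
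\[
\cut(\{2\})=\langle u(y_2)-u(x_2),\delta_3\rangle<0.
\]
In both cases there is no fork, and Lemma \ref{equiv} below gives a polar factorization for every absolutely continuous $\mu$.\\

\textbf{4. The existence statement of \cite{GM2}:} It is asserted there that the cost (\ref{cu}) has an optimal $N$-involution for every bounded $u$ and every absolutely continuous $\mu$. Theorem \ref{fields} shows that this is not so. For $N\geq4$, a non-degenerate analytic field that is not affine has this property only if the identity is always optimal. The variational method of \cite{GM1} differentiates a dual functional built from a Legendre transform. This is legitimate when the supremum defining the transform is attained at a single point, as is assumed in \cite[Theorem 1.3]{GM2}. In our examples it is attained at two points, on a set of positive measure. We do not use the existence theorems of \cite{GM1,GM2}.\\

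\textbf{5. Interacting particles:} For the Coulomb potential, Monge solutions exist when $N=2$ \cite{BDG,CFK} and when $d=1$ \cite{CDD}, so neither restriction in Theorem \ref{pairs} can be dropped. Friesecke \cite{Fr} gave counterexamples to the Monge ansatz on finite sets. For absolutely continuous marginals and $N=3$, counterexamples were found by Gerolin, Kausamo and Rajala \cite{GKR} for $V=-r^2$, and recently by OpenAI \cite{OAI} for the Coulomb potential and for $V=r^{-s}$, $s>0$, $d\geq2$. These are the closest predecessors of Theorem \ref{pairs}. The theorem shows that neither the sign of the force nor the shape of $V$ plays a role. Whether the potential is screened, logarithmic, bounded or of Lennard-Jones type, the ansatz fails for some density, unless it is optimal to put all the particles at the same place.\\

\textbf{6. Graphs:} The complete graph is the case of Gangbo and \'Swi\c{e}ch \cite{GS}. Pass and Vargas-Jim\'enez studied cycles in \cite{PV1}, where they found that the behaviour changes between lengths four and five. In \cite{PV2} they introduced the costs $c_G$ and proved uniqueness and the Monge property for two large classes of graphs. Theorem \ref{graphs} settles the case of an arbitrary connected graph when all the marginals are absolutely continuous. The answer does not depend on which vertex is called $1$.\\

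Two limitations should be mentioned. The smooth densities that we construct have disconnected supports. Also, for an arbitrary cyclically symmetric cost with {\it equal} marginals, we obtain a sufficient condition (the absence of forks) and an obstruction (Proposition \ref{sym}), but we do not claim that they exhaust all cases.

\section{Forks and optimal plans}

We write $\oplus\psi_i$ for the function $X\to\sum_i\psi_i(x_i)$, and $\oplus\psi$ when all the $\psi_i$ are equal to $\psi$. If $c\leq\oplus\psi_i$, the set where equality holds is the {\it contact set}. We use Kantorovich duality \cite{Kel} in its standard form. If $c$ is Lipschitz on a product of compact sets containing the supports of the marginals, then there are Lipschitz functions $\psi_i$ on these sets such that $c\leq\oplus\psi_i$ and every optimal plan is carried by the contact set. Conversely, if a plan is carried by the contact set of some continuous functions $\psi_i$, then it is optimal, and all optimal plans are carried by that set.

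Fix a point $X$ and an index $k$. Consider the block matrices
\[
{\cal H}=(D_{ij}c(X))_{i,j\neq k},\qquad {\cal B}=(D_{ik}c(X))_{i\neq k},\qquad T={\rm diag}(t_iI)_{i\neq k},
\]
and denote by $M_j(t)$, $j\neq k$, the $d\times d$ blocks of the column
\begin{equation}\label{Mt}
M(t)=(I-T{\cal H})^{-1}T{\cal B}.
\end{equation}

\begin{definition}\rm The index $k$ is {\it regular} at $X$ if none of the rational functions $t\to\det M_j(t)$ vanishes identically.
\end{definition}

This is an open condition on $X$. We shall prove the following more precise form of Theorem \ref{main}.

\begin{theorem}\label{main.2} Let $c$ be smooth on $\Omega_1\times\dots\times\Omega_N$.
\begin{enumerate}
\item If $c$ has no fork, then for all absolutely continuous marginals the optimal plan is unique and is a Monge solution.
\item If $(X,Y)$ is a fork and some $k\in U$ is regular at both $X$ and $Y$, then there are smooth marginals for which the optimal plan is unique and is not a Monge solution.
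\end{enumerate}
\end{theorem}

\subsection{Regular indices}

Part (1) of the next lemma shows that Theorem \ref{main.2} contains Theorem \ref{main}. We abbreviate $D_{ij}c(X)$ to $D_{ij}$.

\begin{lemma}\label{regular} The index $k$ is regular at $X$ in each of the following cases.
\begin{enumerate}
\item Every $D_{ij}$ with $i\neq j$ is zero or invertible, and the invertible ones form a connected graph.
\item For every $j\neq k$ there is $l\notin\{j,k\}$ such that the polynomial $s\to\det(D_{jk}+sD_{jl}D_{lk})$ has a non-zero coefficient of degree $0$ or $1$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} (1) Let $k=i_0,i_1,\dots,i_m=j$ be a shortest path. Take $t_i=s$ for $i\in\{i_1,\dots,i_m\}$ and $t_i=0$ otherwise. Expanding (\ref{Mt}) in a geometric series, we get
\[
M_j(t)=s^mD_{i_mi_{m-1}}\cdots D_{i_1i_0}+O(s^{m+1}),
\]
which is invertible for small $s\neq0$.

(2) Take $t_l=s$ small and $t_i=0$ for $i\neq j,l$. As $t_j\to0$, the matrix $M_j(t)/t_j$ tends to
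\[
D_{jk}+sD_{jl}(I-sD_{ll})^{-1}D_{lk}=D_{jk}+sD_{jl}D_{lk}+O(s^2).
\]
By hypothesis, this limit is invertible for small $s\neq0$. \hfill$\square$

\subsection{Thickening a fork}

Optimal plans with two branches over the same set of points go back to Gangbo and McCann \cite{GMc}. We now show that every fork with a regular index lies on such a plan.

\begin{lemma}\label{thick} Let $(X,Y)$ be a fork, let $k\in U$ be regular at $X$ and $Y$, and let $\eps>0$. There are compact sets $K_i\subset\Omega_i$, continuous functions $\psi_i$ on $K_i$, and a probability measure $\pi=\pi'+\pi''$ with the following properties.
\begin{enumerate}
\item $K_i$ is the union of two closed balls of radius less than $\eps$, centered at $x_i$ and $y_i$. They are disjoint if $i\in U$ and equal otherwise. The oscillation of $\psi_i$ on each ball is less than $\eps$. Moreover, $\psi_i(y_i)-\psi_i(x_i)=\lambda_i$ for $i\in U$, and $D^2\psi_1\geq\eps^{-1}I$.
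\item $c\leq\oplus\psi_i$ on $\prod K_i$. The contact set contains $X$, carries $\pi$, and projects injectively into $K_k$.
\item $\pi'$ and $\pi''$ are non-zero positive measures, carried by the products of the balls centered at $X$ and at $Y$ respectively. Their marginals $\mu_i'$ and $\mu_i''$ are smooth, and $\mu_i''\leq\eps\mu_i'$ for $i\notin U$.
\end{enumerate}
\end{lemma}

\textbf{Proof.} By regularity, we can choose numbers $t_i\in(0,\eps)$, $i\neq k$, such that at both $X$ and $Y$ the matrix $T^{-1}-{\cal H}$ is positive definite and all the $M_j(t)$ are invertible. Put $\lambda_i=0$ for $i\notin U$, and define for $i\neq k$
\begin{align*}
\psi_i(z)&=\langle\nabla_ic(X),z-x_i\rangle+\frac{|z-x_i|^2}{2t_i}&&\hbox{for $z$ near $x_i$,}\\
\psi_i(z)&=\lambda_i+\langle\nabla_ic(Y),z-y_i\rangle+\frac{|z-y_i|^2}{2t_i}&&\hbox{for $z$ near $y_i$.}
\end{align*}
For $i\notin U$ the two formulas agree, by (F1). Consider
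\[
\Phi(Z)=c(Z)-\sum_{i\neq k}\psi_i(z_i).
\]
On a product of small balls centered at $X$, this function is uniformly concave in $(z_i)_{i\neq k}$, and its gradient in these variables vanishes at $X$. By the implicit function theorem, for each $z$ close to $x_k$ it has a unique maximum point $\Xi'(z)$ on the slice $\{z_k=z\}$. The map $\Xi'$ is smooth, $\Xi'(x_k)=X$, and for $j\neq k$ the derivative of its $j$-th component at $x_k$ is the $j$-th block of $(T^{-1}-{\cal H})^{-1}{\cal B}$, namely $M_j(t)$. Every component of $\Xi'$ is therefore a diffeomorphism near $x_k$. In the same way we get a map $\Xi''$ near $y_k$, with $\Xi''(y_k)=Y$. Define
\[
\psi_k=\Phi\circ\Xi'\ \hbox{near $x_k$},\qquad \psi_k=\Phi\circ\Xi''\ \hbox{near $y_k$}.
\]
Then $\psi_k(x_k)=c(X)$, and the equality for $J=U$ in (F2) gives $\psi_k(y_k)=c(X)+\lambda_k$. It follows that
\begin{equation}\label{mixed}
(\oplus\psi_i)(X^J)=c(X)+\sum_{i\in J}\lambda_i>c(X^J)\quad\hbox{for $\emptyset\neq J\subsetneq U$.}
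\end{equation}

Take the balls with $i\neq k$ small, and then those with $i=k$ smaller still. The set $\prod K_i$ is a disjoint union of products of balls centered at the points $X^J$. On those with $\emptyset\neq J\subsetneq U$ we have $c<\oplus\psi_i$, by (\ref{mixed}) and continuity. On the other two we have $c\leq\oplus\psi_i$, with equality exactly on the images of $\Xi'$ and $\Xi''$.

Finally, let $\pi'=\Xi'_\#(\rho'dz)$ and $\pi''=\Xi''_\#(\rho''dz)$. Here $\rho',\rho''\geq0$ are smooth, supported in the interiors of the two balls of $K_k$, and positive at their centers. All the marginals are smooth. For $i\notin U$, the density of $\mu_i'$ is bounded below near $x_i=y_i$. Hence $\mu_i''\leq\eps\mu_i'$ if the support of $\rho''$, and then its size, are small enough. It remains to normalize the total mass. \hfill$\square$

\subsection{Proof of Theorem \ref{main.2}}

(1) Choose compact neighborhoods $K_i\subset\Omega_i$ of the supports of the marginals, and Lipschitz potentials $\psi_i$ on $K_i$ given by duality. Let $\Gamma$ be the set of contact points $X$ such that each $x_i$ is an interior point of $K_i$ at which $\psi_i$ is differentiable. By Rademacher's theorem, $\Gamma$ carries every optimal plan, and
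\begin{equation}\label{grad}
\nabla_ic(X)=\nabla\psi_i(x_i)\quad\hbox{for all $X\in\Gamma$ and all $i$.}
\end{equation}
Suppose that $\Gamma$ contains two different points $X,Y$ with $x_1=y_1$. Choose them so that $U$ has as few elements as possible. Condition (F1) follows from (\ref{grad}). With $\lambda_i=\psi_i(y_i)-\psi_i(x_i)$, the inequalities in (F2) hold, and they are equalities for $J=\emptyset$ and $J=U$. If equality held for another $J$, then $X^J$ would belong to $\Gamma$, and the pair $(X,X^J)$ would contradict the minimality of $U$. So $(X,Y)$ is a fork, contrary to the hypothesis. The Borel set $\Gamma$ is thus a graph over the first variable, and it carries only one measure with first marginal $\mu_1$.

(2) Take the marginals of the plan $\pi$ given by Lemma \ref{thick}. This plan is optimal, and every optimal plan is carried by the contact set. A measure on that set is determined by its $k$-th marginal, so $\pi$ is the only optimal plan. If it were carried by a graph over $x_1$, the mutually singular measures $\pi'$ and $\pi''$ would have mutually singular first marginals. This is impossible, since $0\neq\mu_1''\leq\eps\mu_1'$. \hfill$\square$

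\begin{remark}\rm Theorem \ref{main.2} also applies to costs whose mixed derivatives are all singular, such as the cost $\det(x_1,x_2,x_3)$ on $(\R^3)^3$ of Carlier and Nazaret \cite{CN}. Let $X$ be a positively oriented basis whose dual basis has no two orthogonal vectors. For small $\theta\neq0$, the point
\[
Y=(x_1,\ \cos\theta\,x_2+\sin\theta\,x_3,\ -\sin\theta\,x_2+\cos\theta\,x_3)
\]
forms a fork with $X$, with $\lambda_2=\lambda_3=0$. For $k=2$, the linear coefficients in Lemma \ref{regular}(2) are $\langle x_1\times x_3,x_3\times x_2\rangle$ and $\langle x_1\times x_3,x_2\times x_1\rangle$, which are non-zero. So this cost has no Monge solution for some smooth marginals.
\end{remark}

\subsection{Sums of two-body terms}\label{twobody}

Assume that $c=\sum_{i<j}c_{ij}(x_i,x_j)$, and set for $i<j$
\[
w_{ij}=w_{ji}=c_{ij}(x_i,x_j)+c_{ij}(y_i,y_j)-c_{ij}(x_i,y_j)-c_{ij}(y_i,x_j).
\]
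Let $t\in\{0,1\}^N$ be the indicator of $J\subset U$. The term $c_{ij}$ of $c(X^J)$ is an affine function of $(t_i,t_j)$ minus $\frac12w_{ij}(t_i-t_j)^2$. Consequently, there are numbers $\lambda_i$ such that
\begin{equation}\label{cutformula}
c(X^J)=c(X)+\sum_{i\in J}\lambda_i-\frac12\cut(J),\qquad\cut(J)=\sum_{i\in J,\ j\in U\setminus J}w_{ij}.
\end{equation}
Thus (\ref{cuts}) implies (F2), with numbers $\lambda_i$ that tend to $0$ as $Y\to X$. The converse follows by adding the inequalities in (F2) for $J$ and $U\setminus J$. The next lemma produces forks from second derivatives.

\begin{lemma}\label{branch} Let $c$ be a sum of two-body terms that are smooth near $X$. Let $\delta\in(\R^d)^N$ satisfy $\delta_1=0$, and put $U_0=\{i;\,\delta_i\neq0\}$. Assume that
\begin{enumerate}
\item $\sum_{j\in U_0}D_{1j}\delta_j=0$;
\item the ranges of the matrices $D_{1j}$, $j\in U_0$, span $\R^d$;
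\item $\sum_{i\in J,\,j\in U_0\setminus J}\langle D_{ij}\delta_j,\delta_i\rangle>0$ whenever $\emptyset\neq J\subsetneq U_0$.
\end{enumerate}
Then there are forks $(X,Y)$ with $Y$ arbitrarily close to $X$ and $U\supset U_0$.
\end{lemma}

\textbf{Proof.} By (1), (2) and the implicit function theorem, there is a curve $Y=X+\eps\delta+O(\eps^2)$ along which $\nabla_1c$ is constant and only the coordinates in $U_0$ move. Since $w_{ij}=\eps^2\langle D_{ij}\delta_j,\delta_i\rangle+O(\eps^3)$, for small $\eps$ the pair $(X,Y)$ satisfies (\ref{cuts}), as well as (F1) for $i=1$.

Suppose that $v=\nabla_jc(Y)-\nabla_jc(X)\neq0$ for some $j\notin U$. Replace $y_j$ by $y_j+\eta v$ with $\eta>0$ small, and restore the value of $\nabla_1c$ by a change of order $\eta$ in the coordinates in $U_0$. Let $\tilde Y$ be the new point. The cuts of $U\cup\{j\}$ that divide $U$ remain positive. The only other cut separates $j$ from $U$, and for the pair $(X,\tilde Y)$ it equals
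\[
\big[c(\tilde Y)-c(X^U)\big]-\big[c(X^{\{j\}})-c(X)\big]=\eta|v|^2+O(\eta^2)>0.
\]
We have thus enlarged $U$ while keeping the first coordinate fixed and preserving the properties already obtained. After fewer than $N$ such steps, (F1) holds for all $i\notin U$. \hfill$\square$

\subsection{Equal marginals}

With equal marginals there are two new difficulties. A plan may group the points in a way that we did not intend, and a map may exploit the freedom of permuting the coordinates. The following lemma deals with the second one. The {\it symmetrization} of a measure on $(\R^d)^N$ is its average over all permutations of the coordinates.

\begin{lemma}\label{count} Let $\pi=\pi'+\pi''$ be a probability measure on $(\R^d)^N$, where $\pi',\pi''$ are positive and non-zero. Let $\nu'$ and $\nu''$ be the sums of the $N$ marginals of $\pi'$ and $\pi''$, and let $\mu=(\nu'+\nu'')/N$. Suppose that there are disjoint Borel sets $P,Q\subset\R^d$ and an integer $0<q<N$ such that
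\begin{enumerate}
\item $\pi''$-almost every point has $q$ coordinates in $P$ and $N-q$ in $Q$;
\item $\nu'(P)=0$, and $\nu''\leq\nu'/(2N)$ on $Q$.
\end{enumerate}
Then no measure of the form $\gamma=(I,T_2,\dots,T_N)_\#\mu$ has the same symmetrization as $\pi$.
\end{lemma}

\textbf{Proof.} Suppose that $\gamma$ does. Let $E$ be the set of those $x$ for which one of the points $x,T_2x,\dots,T_Nx$ lies in $P$. The part of $\gamma$ above $E$ has the same symmetrization as $\pi''$. Hence $\mu(E)$ equals the mass $|\pi''|$ of $\pi''$, and $\mu|_E\leq\nu''$. On $Q$ we have $\nu''\leq\mu/2$, which forces $\mu(E\cap Q)=0$. Since $\nu''$ is carried by $P\cup Q$, we get
\[
|\pi''|=\mu(E)\leq\mu(P)=\frac qN|\pi''|,
\]
a contradiction. \hfill$\square$\\

Let now $c:\Omega^N\to[-\infty,\infty)$ be a continuous sum of two-body terms, invariant under the cyclic shift. A {\it symmetry} of $c$ is a permutation of the variables that leaves $c$ unchanged.

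\begin{definition}\rm A point $X$ with distinct coordinates is {\it exposed} if there is a real function $\phi$ on $F=\{x_1,\dots,x_N\}$ such that $c\leq\oplus\phi$ on $F^N$, with equality exactly at the images of $X$ under the symmetries of $c$.
\end{definition}

\begin{proposition}\label{sym} Let $X$ be an exposed point at which the hypotheses of Lemma \ref{branch} hold, and assume that some $k\in U_0$ is regular at $X$. Then there is a smooth $\mu$ such that problem $(\ref{MK})$, with all marginals equal to $\mu$, has no Monge solution.
\end{proposition}

\textbf{Proof.} Take a fork $(X,Y)$ from Lemma \ref{branch} with $Y$ close to $X$, and apply Lemma \ref{thick} with a small $\eps<1/(2N)$. The sets $K_i$ are disjoint. Since $\sum\psi_i(x_i)=c(X)=\sum\phi(x_i)$, we may add to the $\psi_i$ constants with sum zero, so as to have $\psi_i(x_i)=\phi(x_i)$. Define $\psi$ on $K=\bigcup K_i$ by $\psi=\psi_i$ on $K_i$.

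If $|Y-X|$ and $\eps$ are small, then $\psi$ is uniformly close to $\phi(x_i)$ on $K_i$. As $X$ is exposed, it follows that $c<\oplus\psi$ on every product $K_{i_1}\times\dots\times K_{i_N}$ that is not the image of $K_1\times\dots\times K_N$ under a symmetry. Therefore $c\leq\oplus\psi$ on $K^N$, and the contact set consists of the images under the symmetries of the contact set $\Gamma$ of Lemma \ref{thick}.

Let $\mu_i$ be the marginals of $\pi$ and let $\mu=\frac1N\sum\mu_i$. The cyclic average of $\pi$ has all its marginals equal to $\mu$, and it is carried by the contact set. So every optimal plan $\gamma$ is carried by that set. Reorder the coordinates of each point so that the $i$-th one lies in $K_i$. This turns $\gamma$ into a measure on $\Gamma$ whose $k$-th marginal is $N\mu|_{K_k}=\mu_k$, and which must then be $\pi$. Hence $\gamma$ and $\pi$ have the same symmetrization. We conclude by Lemma \ref{count}, taking for $P$ the union of the balls centered at $y_i$, $i\in U$, and $Q=\bigcup_{i\notin U}K_i$. \hfill$\square$

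\section{Polar factorizations of order $N$}

In this section $c$ is the cost (\ref{cu}), and indices are taken modulo $N$. We have
\begin{equation}\label{gradu}
\nabla_ic(X)=Du(x_i)^Tx_{i+1}+u(x_{i-1}).
\end{equation}

\begin{lemma}\label{equiv} A smooth field $u$ has a polar factorization of order $N$ with respect to $\mu$ if and only if $(\ref{MK})$, with all marginals equal to $\mu$, has an optimal plan $\pi_S=(I,S,\dots,S^{N-1})_\#\mu$, where $S$ is an $N$-involution. This is the case if the optimal plan is unique and is a Monge solution.
\end{lemma}

\textbf{Proof.} Assume (\ref{polar}), and let $\gamma$ be a cyclically invariant plan. For $\gamma$-almost every $X$,
\[
\langle u(x_1),x_2\rangle-H(X)\leq\langle u(x_1),Sx_1\rangle-H(x_1,Sx_1,\dots,S^{N-1}x_1).
\]
The integral of $H$ vanishes for both $\gamma$ and $\pi_S$, so $\int c\,d\gamma\leq\int c\,d\pi_S$. Every plan has the same value as its cyclic average, and therefore $\pi_S$ is optimal.

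Conversely, let $\pi_S$ be optimal. The average $\psi$ of the $N$ dual potentials satisfies $c\leq\oplus\psi$ on $K^N$, with equality $\pi_S$-almost everywhere. Then (\ref{polar}) holds with
\[
H(X)=\langle u(x_1),x_2\rangle-\psi(x_1)+\frac1N(\oplus\psi-c)(X).
\]
Finally, a unique optimal plan is cyclically invariant. If $x_2=Sx_1$ almost everywhere for this plan, then $x_{i+1}=Sx_i$ for all $i$, and so $S$ is an $N$-involution. \hfill$\square$\\

From now on, $u$ is as in Theorem \ref{fields}. By Sard's theorem and analyticity, $Du$ is invertible on a dense open set. We call $u$ {\it symmetric} (resp.\ {\it skew}) if $u(x)=Ax+b$ with $A^T=A$ (resp.\ $A^T=-A$). Two elementary facts will be used.
\begin{enumerate}
\item[(A)] If $Du(x)=\lambda(x)B$ on a non-empty open set, with $B$ invertible and $\lambda$ scalar, then $u$ is affine. Indeed, the $i$-th component of $B^{-1}u$ locally depends only on the $i$-th coordinate, and its derivative is $\lambda$. Since $d\geq2$, $\lambda$ is locally constant, and analyticity does the rest.
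\item[(B)] If $\kappa Du(x)^T+\kappa'Du(y)=0$ for all $x,y\in\Omega$, with $(\kappa,\kappa')\neq(0,0)$, then $u$ is symmetric or skew. Indeed, $Du$ is then constant and proportional to its transpose.
\end{enumerate}

\subsection{Exposed cycles}

The main difficulty is that optimal cycles may have a shorter period, or pass several times through the same point. We show that such repetitions can be removed.

\begin{proposition}\label{cycles} If $u$ is neither $N$-monotone nor symmetric, then the exposed points of $\Omega^N$ contain a non-empty open set.
\end{proposition}

\textbf{Proof.} A {\it word} on $n$ letters is an element $w$ of $\{1,\dots,n\}^N$. Its {\it count vector} $m(w)\in\R^n$ records how many times each letter occurs. Its {\it value} at $a\in\Omega^n$ is $c_w(a)=c(a_{w_1},\dots,a_{w_N})$. Two words are {\it equivalent} if they have the same count vector and the same function $c_w$. We say that $w$ is {\it dominant} at $a$ if there is $\phi\in\R^n$ such that
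\[
c_{w'}(a)\leq\langle\phi,m(w')\rangle\quad\hbox{for all words $w'$,}
\]
with equality exactly when $w'$ is equivalent to $w$. This condition is open in $a$, since a constant can be added to $\phi$. It persists if we delete the letters that $w$ does not use.

A {\it mixture} is a probability measure on the set of words. Its count vector and its value are defined by averaging. It is {\it best} at $a$ if it has the largest value among the mixtures with the same count vector. We need two observations.

\smallskip
(i) {\it For $a$ in a dense open subset of $\Omega^n$, the count vector of any mixture is that of a best mixture made of dominant words.} Indeed, by analyticity, there is a dense open set on which inequivalent words give different points $(m(w),c_w(a))$. Consider the convex hull of these points. By linear programming duality, its highest point above a given count vector lies in a face on which some function $(m,v)\to v-\langle\phi,m\rangle$ is maximal. Each vertex of that face is the only maximum point of a nearby function of the same form, and so corresponds to a dominant word.

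\smallskip
(ii) Let $w$ be dominant at $a$. Duplicate some of the letters, and place every copy near the point $a_\alpha$ of the letter $\alpha$ that it copies. A word in the new alphabet is a {\it lift} of the word obtained by forgetting the duplication. Fix the count vector of some mixture of lifts of $w$. {\it If the new points are close enough to the old ones, every best mixture with this count vector is made of lifts of words equivalent to $w$.} Indeed, the mixtures with this count vector form a fixed polytope. For close enough points, each of its best vertices is also best in the limit where the copies coincide. In that limit the value is at most $\langle\phi,m(w)\rangle$, with equality exactly for the mixtures described.

\smallskip
Since $u$ is not $N$-monotone, there is an open set of $a\in\Omega^N$ at which the word $(1,\dots,N)$ has a larger value than the uniform mixture of the constant words. By (i), some non-constant word is dominant somewhere. Among all words that are dominant somewhere, choose one, $w$, that uses the largest number $n$ of letters. Then $2\leq n\leq N$, and $w$ is dominant on a non-empty open set $O\subset\Omega^n$. After shrinking $O$, we may assume that for $a\in O$ the points $a_\alpha$ are distinct and the matrices $B_\alpha=Du(a_\alpha)$ are invertible.

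\smallskip
{\it Step 1. If $w_i=w_j$, then $\nabla_ic=\nabla_jc$ at $(a_{w_1},\dots,a_{w_N})$ for all $a\in O$.}

Suppose that this fails for a letter $\alpha$, which occurs $q$ times. Let $\bar g$ be the mean of the gradients $g_i=\nabla_ic$ over the positions of $\alpha$, so that $q\bar g$ is the gradient of $c_w$ in $a_\alpha$. Choose such a position $i$ and a vector $v$ with $\langle g_i-\bar g,v\rangle>0$. Place a copy $\alpha'$ of $\alpha$ at $a_\alpha+\eps v$. The lift of $w$ that has $\alpha'$ in position $i$ only has value
\[
c_w(a)+\eps\langle g_i,v\rangle+O(\eps^2).
\]
Consider, with the same count vector, a mixture of lifts of words equivalent to $w$, none of which uses both $\alpha$ and $\alpha'$. It gives weight $1/q$ to the words that use $\alpha'$, so its value is
\[
c_w(a)+\eps\langle\bar g,v\rangle+O(\eps^2).
\]
For small $\eps>0$ such a mixture is not best, and this remains true after a small displacement of the $n+1$ points. By (i) and (ii), some dominant word then uses $n+1$ letters. This contradicts the choice of $n$.

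\smallskip
{\it Step 2. Up to relabeling, $w$ is the word $(1,\dots,n)$ repeated $N/n$ times, and the only words equivalent to $w$ are its cyclic shifts. If $u$ is skew, then $n\geq3$.}

Consider two occurrences $(r,\alpha,p)$ and $(r',\alpha,p')$ of a letter $\alpha$, each written with its predecessor and its successor. By Step 1, (\ref{gradu}) and analyticity,
\begin{equation}\label{ident}
Du(a_\alpha)^T(a_p-a_{p'})+u(a_r)-u(a_{r'})=0\quad\hbox{for all $a\in\Omega^n$.}
\end{equation}
Let also $e_{\alpha\beta}(w)$ be the number of times that $\beta$ follows $\alpha$ in $w$. For $\alpha\neq\beta$, the mixed derivative of $c_w$ in $a_\alpha$ and $a_\beta$ is
\begin{equation}\label{edges}
e_{\alpha\beta}(w)Du(a_\alpha)^T+e_{\beta\alpha}(w)Du(a_\beta).
\end{equation}

Assume first that $u$ is not skew. If $p\neq p'$, we may suppose that $p\neq\alpha$. Differentiating (\ref{ident}) in $a_p$ gives $Du(a_\alpha)^T+\kappa Du(a_p)=0$ with $\kappa\in\{0,\pm1\}$, which contradicts (B). So each letter determines its successor, and $w$ has the stated form. By (\ref{edges}) and (B), an equivalent word has the same numbers $e_{\alpha\beta}$ for $\alpha\neq\beta$. These account for all its $N$ transitions, so it is a cyclic shift of $w$.

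Assume now that $u$ is skew. Then (\ref{ident}) says that $a_r-a_p=a_{r'}-a_{p'}$ identically. Hence each letter is of one of two kinds. Either it has a fixed predecessor and a fixed, different, successor, or else its predecessor equals its successor at every occurrence. If all letters were of the second kind, $w$ would alternate between two letters. It would then have the same value as the mixture of constant words with the same count vector, and would not be dominant. So let $\alpha$ be of the first kind, with predecessor $r$ and successor $p\neq r$. If $p$ were of the second kind, the string $\alpha,p,\alpha$ would occur, giving $p=r$. Thus $p$ is of the first kind, and by induction so are all the letters. It follows that $w$ has the stated form, with $n\geq3$. By (\ref{edges}), an equivalent word satisfies $e_{\alpha,\alpha+1}-e_{\alpha+1,\alpha}=N/n$ for all $\alpha$ modulo $n$. This again accounts for all its transitions.

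\smallskip
{\it Step 3. We have $n=N$.}

We claim that there are $a\in O$ and vectors $\delta_1,\dots,\delta_n$ such that, with $\delta_{n+1}=\delta_1$,
\begin{equation}\label{frustr}
\prod_{\alpha=1}^n\langle B_\alpha\delta_\alpha,\delta_{\alpha+1}\rangle<0.
\end{equation}
The two factors that contain $\delta_1$ are $\langle\delta_1,B_1^T\delta_2\rangle$ and $\langle\delta_1,B_n\delta_n\rangle$. It is therefore enough to make $B_1^T\delta_2$ and $B_n\delta_n$ linearly independent, and the other factors non-zero. If $n\geq3$, a generic choice of $\delta_2,\dots,\delta_n$ does this. If $n=2$, it can be done unless $B_2$ is a multiple of $B_1^T$. If that happened throughout $O$, then $u$ would be symmetric or skew by (A), and both cases are excluded when $n=2$. This proves the claim.

Replace each letter $\alpha$ by two copies, placed at points $b_\alpha^\pm$ close to $a_\alpha\pm\eps\delta_\alpha$. By (\ref{frustr}) we can arrange that (i) and (ii) apply, and that the numbers
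\[
\omega_\alpha=\frac14\langle u(b_\alpha^+)-u(b_\alpha^-),\,b_{\alpha+1}^+-b_{\alpha+1}^-\rangle
\]
have a negative product. Give the same count to the two copies of each letter. A lift of $w$ is described by signs $s\in\{\pm1\}^N$, and its value is
\[
C+\sum_{i=1}^N\ell_is_i+\sum_{i=1}^N\omega_is_is_{i+1},
\]
where $\ell_i$ and $\omega_i$ have period $n$. The linear term averages to zero in every mixture with the chosen count vector. Put $\Sigma=\sum_{i=1}^N|\omega_i|$ and $\sigma=\min|\omega_i|>0$. If $s$ has period $n$, the last sum has a negative term in each period, and so is at most $\Sigma-2\sigma N/n$. On the other hand, there is a sequence $s$ for which it is at least $\Sigma-2\sigma$, and the even mixture of $s$ and $-s$ has the chosen count vector.

If $n<N$, a best mixture must therefore contain a lift that does not have period $n$. Such a lift uses more than $n$ letters, and by (i) it can be taken to be dominant. This contradiction shows that $n=N$. By Step 2, every point of $O$ is then exposed. \hfill$\square$\\

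Symmetric fields are handled by an explicit configuration.

\begin{lemma}\label{odd} If $u$ is symmetric and not $N$-monotone, and $N$ is odd, then there is an exposed point in $\Omega^N$.
\end{lemma}

\textbf{Proof.} The matrix $A$ has a negative eigenvalue. Let $e$ be a corresponding eigenvector, so short that $x_0+te\in\Omega$ for $|t|\leq1$, for some $x_0\in\Omega$. On points $x_j=x_0+t_je$, the cost is a function of the form $\oplus f$ plus a positive multiple of $-\sum t_jt_{j+1}$. Let $\theta=\pi(N-1)/N$, so that $e^{i\theta}$ is a primitive $N$-th root of unity. The discrete Fourier transform gives
\[
-\sum_jt_jt_{j+1}\leq-\cos\theta\sum_jt_j^2,
\]
with equality if and only if $t_{j-1}+t_{j+1}=2t_j\cos\theta$ for all $j$.

Restrict $t_j$ to the values ${\rm Re}(\zeta_je^{i\tau})$, where $\zeta_j^N=1$. For $\tau\in[0,2\pi)$ outside a finite set, these $N$ values are distinct, and the last relation holds only when $\zeta_{j-1}+\zeta_{j+1}=2\zeta_j\cos\theta$. Two unit vectors with a non-zero sum are determined by that sum, so $\{\zeta_{j-1},\zeta_{j+1}\}=\{e^{i\theta}\zeta_j,e^{-i\theta}\zeta_j\}$. Equality thus holds exactly for the cyclic shifts of $t_j=\cos(j\theta+\tau)$ and of its reversal. Reversal is a symmetry of $c$, because $A^T=A$. \hfill$\square$

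\subsection{Proof of Theorem \ref{fields}}

We begin with sufficiency, using Lemma \ref{equiv}. In case (1) we have $c(X)\leq\sum\langle u(x_i),x_i\rangle$, and $S=I$ is optimal. In the other two cases we may take $b=0$, since $b$ adds the same constant to the value of every plan.

In case (2), Brenier's theorem shows that $\int\langle Ax,y\rangle\,d\gamma$ has a unique maximizer among plans with both marginals $\mu$, and that it is induced by a map $S$. By uniqueness it is symmetric, so $S^2=I$ and $S^N=I$. The plan $\pi_S$ then maximizes each term of (\ref{cu}) separately.

In case (3), put $C=A^{-1}A^T$. Since $AC=A^T$ and $A^TC=AC^2=A$, we have
\[
c(X)=\langle A^Tx_1+Ax_3,\ Cx_2+x_4\rangle.
\]
After invertible linear changes of the four variables, this is the cost $c_G$ of the cycle of length four. That graph is distance-hereditary, so the optimal plan is unique and is a Monge solution by Theorem \ref{graphs}, which is proved independently in Section \ref{secgraphs} (see also \cite{PV1}).

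For necessity, assume that none of (1), (2), (3) holds. By Proposition \ref{cycles} or Lemma \ref{odd}, there is an exposed point $X$ at which all the matrices $B_i=Du(x_i)$ are invertible. By (\ref{gradu}), the non-zero off-diagonal blocks are $D_{i,i+1}=B_i^T$ and $D_{i,i-1}=B_{i-1}$, so every index is regular by Lemma \ref{regular}(1). In view of Proposition \ref{sym} and Lemma \ref{equiv}, it suffices to find $\delta_2,\dots,\delta_N$ such that
\begin{equation}\label{chain}
B_1^T\delta_2+B_N\delta_N=0\quad\hbox{and}\quad\langle B_i\delta_i,\delta_{i+1}\rangle>0\ \hbox{ for $2\leq i\leq N-1$.}
\end{equation}

Let $N\geq5$. Take any $\delta_2\neq0$, which determines $\delta_N\neq0$. Choose $\delta_{N-1},\dots,\delta_4$ in turn, each in the open half-space required by (\ref{chain}). Since $d\geq2$, we can arrange that $B_3^T\delta_4$ is not parallel to $B_2\delta_2$. Then some $\delta_3$ has a positive scalar product with both vectors, and (\ref{chain}) holds.

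Let $N=4$. Now $u$ is not symmetric, so $X$ can vary in an open set. We have $\delta_4=-B_4^{-1}B_1^T\delta_2$, and a suitable $\delta_3$ exists unless $B_3^T\delta_4$ is a negative multiple of $B_2\delta_2$. Hence (\ref{chain}) can be solved unless
\[
B_3^TB_4^{-1}B_1^T=\lambda B_2\quad\hbox{for some $\lambda>0$.}
\]
Suppose that this holds on the whole open set. Varying $x_2$ and using (A), we find that $u(x)=Ax+b$ with $(A^{-1}A^T)^2=\lambda I$. Taking determinants gives $\lambda=1$, which is the excluded case (3). \hfill$\square$

\section{Radial pair interactions}

In this section $c=-\sum_{i<j}V(|x_i-x_j|)$. If $V\geq V(0)$, the diagonal plan is optimal. Assume therefore that $V(r_1)<V(0)$ for some $r_1>0$. Take a level strictly between $V(r_1)$ and $V(0)$, and apply the mean value theorem between $r_1$ and the last point before $r_1$ where $V$ is at that level. This gives $r_0>0$ with
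\[
V(r_0)<V(0)\quad\hbox{and}\quad V'(r_0)<0.
\]
Consider the equilateral triangle in $\R^2\subset\R^d$ with vertices
\[
a_1=(0,\sqrt3r_0/2),\qquad a_2=(-r_0/2,0),\qquad a_3=(r_0/2,0).
\]
We shall put one particle at $a_2$, one at $a_3$, and the remaining $m=N-2$ at or near $a_1$. For two particles at distance $r$ in the direction of the unit vector $n$, the mixed derivative of the cost is
\begin{equation}\label{DV}
D_{ij}=V''(r)\,n\otimes n+\frac{V'(r)}r\,(I-n\otimes n).
\end{equation}

\begin{lemma}\label{triangle} If $(x_1,x_2,x_3)$ is close enough to $(a_1,a_2,a_3)$, the matrices $(\ref{DV})$ satisfy the three conditions of Lemma \ref{branch} for some $\delta$ with $U_0=\{2,3\}$. They also satisfy the condition of Lemma \ref{regular}(2) with $k=2$.
\end{lemma}

\textbf{Proof.} The ranges of $D_{12}$ and $D_{13}$ contain two different hyperplanes, so they span $\R^d$. The solution space of $D_{12}\delta_2+D_{13}\delta_3=0$ thus varies continuously with the triangle, and it suffices to consider $(a_1,a_2,a_3)$ itself.

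Put $\alpha=-V''(r_0)$, $\beta=-V'(r_0)/r_0>0$ and $R={\rm diag}(-1,1)$. On $\R^2$ we have
\[
D_{12}=-\frac14\begin{pmatrix}\alpha+3\beta&\sqrt3(\alpha-\beta)\\ \sqrt3(\alpha-\beta)&3\alpha+\beta\end{pmatrix},\qquad D_{13}=RD_{12}R,\qquad D_{23}=-\begin{pmatrix}\alpha&0\\0&\beta\end{pmatrix}.
\]
If $\alpha\geq\beta$, take $\delta_2=(3\alpha+\beta,\sqrt3(\beta-\alpha))$ and $\delta_3=R\delta_2$. Then $D_{12}\delta_2=(-4\alpha\beta,0)=-D_{13}\delta_3$, and
\[
\langle D_{23}\delta_3,\delta_2\rangle=\alpha(3\alpha+\beta)^2-3\beta(\alpha-\beta)^2>0.
\]
If $\alpha<\beta$, take $\delta_2=(\sqrt3(\beta-\alpha),\alpha+3\beta)$ and $\delta_3=-R\delta_2$. Then $D_{12}\delta_2=(0,-4\alpha\beta)=-D_{13}\delta_3$, and
\[
\langle D_{23}\delta_3,\delta_2\rangle=\beta(\alpha+3\beta)^2-3\alpha(\beta-\alpha)^2>0.
\]

For the last assertion, let $\{j,l\}=\{1,3\}$. If $\alpha\neq0$, then $D_{j2}$ is invertible. If $\alpha=0$, its kernel is spanned by the direction $n$ of the side $a_ja_2$, and the linear coefficient of $\det(D_{j2}+sD_{jl}D_{l2})$ is a non-zero multiple of $\langle D_{l2}n,D_{jl}n\rangle$. These two vectors are non-zero, lie in the plane of the triangle, and are normal to its other two sides. Their scalar product is therefore non-zero. \hfill$\square$

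\subsection{Proof of Theorem \ref{pairs}}

Suppose that there is an exposed point $X$ with $x_2=a_2$, $x_3=a_3$ and all other coordinates close to $a_1$. Lemma \ref{triangle}, applied to the triangles $(x_j,a_2,a_3)$ with $j\neq2,3$, then gives all the hypotheses of Proposition \ref{sym} with $k=2$, and the theorem follows. This settles the case $V(0)=+\infty$, in which every point with distinct coordinates is exposed by a constant function.

Assume from now on that $V(0)$ is finite, and let $\kappa=V(0)-V(r_0)>0$. A configuration with $n_i$ particles at $a_i$ has cost $C-\frac\kappa2\sum n_i^2$, for a constant $C$. With $(m_1,m_2,m_3)=(m,1,1)$, there is thus a function $\phi$ on $\{a_1,a_2,a_3\}$ such that
\begin{equation}\label{counts}
\oplus\phi-c=\frac\kappa2\sum_{i=1}^3(n_i-m_i)^2\quad\hbox{on $\{a_1,a_2,a_3\}^N$.}
\end{equation}
By continuity, if $\psi$ is close to $\phi(a_i)$ on a small set near each $a_i$, then $c<\oplus\psi$ for all configurations in these sets whose occupation numbers differ from $(m,1,1)$. We distinguish two cases, according to whether the particles near $a_1$ can be held together by a quadratic potential.

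\smallskip
{\it Case 1: $(V(r)-V(0))/r^2$ is not bounded below as $r\to0$.} For large $L$, maximize
\[
E(z_1,\dots,z_m)=c(z_1,\dots,z_m,a_2,a_3)-L\sum_{l=1}^m|z_l-a_1|^2
\]
over points $z_l$ in a fixed small closed ball centered at $a_1$. Comparison with $z_l=a_1$ shows that, uniformly over all maximizers, $z_l\to a_1$ and then $L\sum|z_l-a_1|^2\to0$ as $L\to\infty$. In particular, the maximizers are interior.

Every maximizer has distinct coordinates. Indeed, suppose that $z_1$ coincides with $q\geq1$ other points, and move it by $h$ or $-h$. All terms of $E$ other than these $q$ interactions are smooth in $z_1$. For one of the two signs, $E$ therefore changes by at least $q(V(0)-V(|h|))-C'|h|^2$. This is positive for suitable small $h$, a contradiction.

Fix a maximizer. Extend $\phi|_{\{a_2,a_3\}}$ to its coordinates by the values $\phi(a_1)+L|z_l-a_1|^2+\eta$, where the constant $\eta$ is chosen so that $(z_1,\dots,z_m,a_2,a_3)$ is a point of contact. Then $\eta\to0$ as $L\to\infty$. By (\ref{counts}), we have strict inequality for configurations on these $N$ points with the wrong occupation numbers. For those with the right ones the inequality holds, and equality means that $E$ is maximal. It then forces the coordinates to be distinct. We have found an exposed point of the required form.

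\smallskip
{\it Case 2: $V(r)\geq V(0)-C_0r^2$ for small $r$.} Consider the three-marginal cost
\[
\hat c(z,x_2,x_3)=-mV(|z-x_2|)-mV(|z-x_3|)-V(|x_2-x_3|).
\]
The factor $m$ does not affect the conclusions of Lemma \ref{triangle}. So $\hat c$ has forks $(X,Y)$ with $X=(a_1,a_2,a_3)$, $U=\{2,3\}$ and $Y$ arbitrarily close to $X$, and the index $2$ is regular at both points. Let $K_i$, $\psi_i$ and $\hat\pi$ be given by Lemma \ref{thick}, with a small $\eps<1/(2N)$, and let $g=\oplus\psi_i-\hat c\geq0$. Define $\psi$ on $K_1$, $K_2$, $K_3$ to be $\psi_1/m$, $\psi_2$, $\psi_3$ respectively, plus constants chosen so that $\psi(a_i)=\phi(a_i)$.

If $|Y-X|$ and $\eps$ are small, then $c<\oplus\psi$ for configurations with the wrong occupation numbers. For $z_1,\dots,z_m$ in the ball $K_1$, with mean $\bar z$, and for $x_2\in K_2$, $x_3\in K_3$, we have
\begin{align*}
(\oplus\psi-c)(z_1,\dots,z_m,x_2,x_3)&=\frac1m\sum_lg(z_l,x_2,x_3)+\sum_{l<l'}\big(V(|z_l-z_{l'}|)-V(0)\big)\\
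&\geq g(\bar z,x_2,x_3)+\Big(\frac{\eps^{-1}-C_1}{2m}-mC_0\Big)\sum_l|z_l-\bar z|^2,
\end{align*}
where $C_1$ bounds the second derivatives of $\hat c$ near $X$. For small $\eps$ it follows that $c\leq\oplus\psi$. Moreover, the contact points are the permutations of the points $(z,\dots,z,x_2,x_3)$ with $g(z,x_2,x_3)=0$.

Let $\pi$ be the image of $\hat\pi$ under $(z,x_2,x_3)\to(z,\dots,z,x_2,x_3)$, and let $\mu$ be the average of its marginals, which is smooth. As in the proof of Proposition \ref{sym}, every optimal plan for $\mu$ is carried by the contact set. Its symmetrization is determined by $\mu|_{K_2}$, and so equals that of $\pi$. Lemma \ref{count}, with $Q=K_1$ and $P$ the union of the balls centered at $y_2$ and $y_3$, shows that there is no Monge solution. \hfill$\square$

\section{Costs attached to graphs}\label{secgraphs}

For $\delta\in(\R^d)^N$, put $({\cal A}\delta)_i=\sum_{j\sim i}\delta_j$, where $\sim$ denotes adjacency in $G$. The {\it support} of $\delta$ is $U=\{i;\,\delta_i\neq0\}$. We call $\delta$ a {\it branching} if $U$ is neither empty nor the whole vertex set, and
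\begin{equation}\label{branching}
({\cal A}\delta)_j=0\ \hbox{ for $j\notin U$},\qquad\cut(J)=\sum_{i\in J,\ j\in U\setminus J,\ i\sim j}\langle\delta_i,\delta_j\rangle>0\ \hbox{ for $\emptyset\neq J\subsetneq U$.}
\end{equation}
By (\ref{cutformula}), $(X,Y)$ is a fork for $c_G$ exactly when $Y-X$ is a branching that vanishes at the vertex $1$. The cost $c_G$ satisfies the hypothesis of Theorem \ref{main}, so Theorem \ref{graphs} follows from Propositions \ref{DH} and \ref{nonDH} below.

We use the following result of Bandelt and Mulder \cite{BM}. Two vertices are {\it twins} if every other vertex is adjacent to both of them or to neither.

\begin{theorem}\label{BMthm} Let $G$ be a finite connected graph with at least two vertices.
\begin{enumerate}
\item If $G$ is distance-hereditary, then it has a vertex of degree one or a pair of twins.
\item If it is not, then it has one of the following as an induced subgraph: a cycle of length at least five; a $5$-cycle with one chord; a $5$-cycle with two chords issuing from the same vertex; a $6$-cycle with one chord joining opposite vertices.
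\end{enumerate}
\end{theorem}

\begin{proposition}\label{DH} A connected distance-hereditary graph has no branching.
\end{proposition}

\textbf{Proof.} We argue by induction, the case of one vertex being trivial. Deleting a vertex of degree one, or one of two twins, leaves a connected distance-hereditary graph. It is thus enough to show that a branching $\delta$ would pass to the smaller graph. Note that $|U|\geq2$, since otherwise $({\cal A}\delta)_j\neq0$ at a neighbor $j$ of $U$.

Let $b$ have the single neighbor $a$. If $\delta_b=0$, then $\delta_a=({\cal A}\delta)_b=0$. If $\delta_b\neq0$, then $\langle\delta_a,\delta_b\rangle=\cut(\{b\})>0$, so $a\in U$. In both cases the restriction of $\delta$ to $G-b$ is a branching. In the second case, its cuts are those of $\delta$ that keep $a$ and $b$ together.

Let now $a,b$ be twins. Let $s$ be the sum of the $\delta_j$ over their common neighbors, and let $\theta=1$ if $a\sim b$ and $\theta=0$ otherwise. If $\delta_a\neq0$ and $\delta_b=0$, then $s+\theta\delta_a=({\cal A}\delta)_b=0$, and
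\[
\cut(\{a\})=\langle\delta_a,s\rangle=-\theta|\delta_a|^2\leq0,
\]
which is impossible. So $U$ contains both twins or neither. If it contains both, then $\delta_a+\delta_b\neq0$. Indeed, either $U=\{a,b\}$ and $\theta\langle\delta_a,\delta_b\rangle>0$, or $U$ is larger and $\langle\delta_a+\delta_b,s\rangle=\cut(\{a,b\})>0$.

Delete $b$ and replace $\delta_a$ by $\delta_a+\delta_b$. This does not change ${\cal A}\delta$ outside $U$, and the new cuts are cuts of $\delta$ that keep the twins together. We obtain a branching of $G-b$. \hfill$\square$\\

For the converse we need a branching that vanishes at a prescribed vertex. We get it from a non-negative quadratic form with a large kernel. This device is close in spirit to Colin de Verdi\`ere's graph parameter \cite{CdV}, and to the use of the off-diagonal Hessian to bound the dimension of optimal plans in \cite{Pa2}; see also \cite{BF}.

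\begin{lemma}\label{corank} If $G$ is connected and not distance-hereditary, and $d\geq2$, then there is a symmetric block diagonal matrix ${\cal D}={\rm diag}({\cal D}_1,\dots,{\cal D}_N)$ such that ${\cal D}-{\cal A}$ is non-negative and has a kernel of dimension $d+1$.
\end{lemma}

\textbf{Proof.} Call a vector $\delta$ with support $U$ {\it tight} if the quadratic form
\[
Q_\delta(t)=\sum_{\{i,j\}\subset U,\ i\sim j}\langle\delta_i,\delta_j\rangle(t_i-t_j)^2
\]
is positive for every non-constant $t\in\R^U$.

Each graph in Theorem \ref{BMthm}(2) consists of an induced path $p_0,\dots,p_m$ with $m\geq3$, and one more vertex $v$ that is adjacent to both $p_0$ and $p_m$. Identify a plane in $\R^d$ with $\mathbb C$ and set
\[
\delta_{p_0}=L,\qquad\delta_{p_l}=e^{i\pi l/m}\ \hbox{ for $0<l<m$},\qquad\delta_{p_m}=-L-\sum_{0<l<m,\ p_l\sim v}\delta_{p_l},
\]
with $\delta=0$ off the path. For large $L$, consecutive vectors have positive scalar products. So there is a tight vector such that
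\[
\delta_v=0,\qquad({\cal A}\delta)_v=0,\qquad\hbox{and $U$ contains a neighbor $i_0$ of $v$.}
\]
Among all such vectors, take one with the largest support.

We claim that $({\cal A}\delta)_j=0$ for all $j\notin U$. Suppose that $s=({\cal A}\delta)_j\neq0$ for some such $j$. Set $\delta_j=\eps s$ and, if $j\sim v$, subtract $\eps s$ from $\delta_{i_0}$. This preserves the conditions at $v$. For $t\in\R^U$ normalized by $t_{i_0}=0$, and for the value $\tau$ at $j$, the new quadratic form equals
\[
Q_\delta(t)+\eps|s|^2\tau^2+O\big(\eps|t|^2+\eps|t||\tau|+\eps^2\tau^2\big).
\]
It is positive definite for small $\eps>0$, which contradicts maximality and proves the claim.

Let $W$ be the space of vectors that vanish at $v$. For $i\neq v$, choose a symmetric matrix ${\cal D}_i^0$ with ${\cal D}_i^0\delta_i=({\cal A}\delta)_i$. This is possible by the claim. Let ${\cal M}_0$ be the compression of ${\cal D}^0-{\cal A}$ to $W$. Then ${\cal M}_0\delta=0$, and the quadratic form of ${\cal M}_0$ takes the value $Q_\delta(t)$ at the vector $(t_i\delta_i)_i$. These vectors make up the kernel of the block diagonal operator ${\cal P}$ on $W$ whose $i$-th block is the orthogonal projection onto $\delta_i^\perp$. Since $\delta$ is tight, for large $\Lambda$ the operator ${\cal M}={\cal M}_0+\Lambda{\cal P}$ is non-negative, with kernel $\R\delta$. We take ${\cal D}_i={\cal D}_i^0+\Lambda{\cal P}_i$ for $i\neq v$.

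Let ${\cal B}:\R^d\to W$ be the block column of ${\cal A}$ corresponding to $v$. Since ${\cal B}^T\delta=({\cal A}\delta)_v=0$, we can write ${\cal B}={\cal M}{\cal C}$. Put ${\cal D}_v={\cal C}^T{\cal M}{\cal C}$. The quadratic form of ${\cal D}-{\cal A}$ at $(\xi,\eta)\in\R^d\times W$ is then
\[
\langle{\cal M}(\eta-{\cal C}\xi),\,\eta-{\cal C}\xi\rangle.
\]
It is non-negative, and vanishes exactly when $\eta-{\cal C}\xi\in\R\delta$. \hfill$\square$

\begin{proposition}\label{nonDH} If $G$ is connected and not distance-hereditary, and $d\geq2$, then there is a branching that vanishes at the vertex $1$.
\end{proposition}

\textbf{Proof.} By Lemma \ref{corank}, the kernel of ${\cal D}-{\cal A}$ contains non-zero vectors with $\delta_1=0$. Take one with the smallest support $U$. For $j\notin U$ we have $({\cal A}\delta)_j={\cal D}_j\delta_j=0$. For $\emptyset\neq J\subsetneq U$, let $\delta^J$ be equal to $\delta$ on $J$ and to zero elsewhere. By minimality, $\delta^J$ is not in the kernel, and therefore
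\[
0<\langle({\cal D}-{\cal A})\delta^J,\delta^J\rangle=-\langle({\cal D}-{\cal A})\delta^J,\delta^{U\setminus J}\rangle=\cut(J).
\]
Thus $\delta$ satisfies (\ref{branching}). This also completes the proof of Theorem \ref{graphs}. \hfill$\square$

\end{document}
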